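\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}

\title{\Large\bf Polynomial growth harmonic functions without nonnegative curvature: semiplanar graphs, manifolds and random planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
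We prove the polynomial growth harmonic function theorem with a topological hypothesis in place of nonnegative curvature, volume doubling and the Poincar\'e inequality. On a polygonal complex of finite type, the dimension of the space of harmonic functions of growth degree at most $d$ is bounded linearly in $d$ in terms of a single capacity. With bounded degrees, quadratic volume growth suffices, and no weaker volume bound does. The same estimate holds on noncollapsed manifolds of any dimension with Ricci curvature bounded below. Finally, we prove the theorem for the uniform infinite planar triangulation and quadrangulation and for all infinite critical Fortuin--Kasteleyn maps. This answers a question of Benjamini, Duminil-Copin, Kozma and Yadin.
\end{abstract}

\section{Introduction}

In this paper, we ask what forces the harmonic functions of a given polynomial growth to form a finite dimensional space. The usual answer is nonnegative curvature, or the scale invariant inequalities that it implies. We shall see that up to quadratic volume growth, topology does the same job. If the space has finite first homology, then every end of the complement of a large connected set has connected boundary. A harmonic map with many independent components must stretch this boundary to a great length, and the length-area principle turns the stretching into growth. The argument really involves a capacity and not the volume, and it needs no bound on the degrees of vertices or faces. For this reason it also reaches random planar maps, whose curvature is unbounded below.

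We first recall the history of the problem. For a graph or a complete manifold with base point $o$, let $H^d$ be the space of harmonic functions $u$ with $|u(x)|\le C(1+\mathrm{dist}(o,x))^d$ for some $C$. Yau conjectured that $\dim H^d<\infty$ under nonnegative Ricci curvature. Colding and Minicozzi \cite{CM1} proved this from the volume doubling property and the Poincar\'e inequality, and the sharp order in $d$ was found in \cite{CM2,Li}. Variants based on mean value inequalities appear in \cite{Li,LQSZ}, and Liouville theorems for manifolds with thin ends in \cite{So,Ca}. On smooth surfaces one can use uniformization instead, see Li and Tam \cite{LT}. That tool is available neither on graphs nor in higher dimensions.

Delmotte \cite{De} carried the theorem of Colding and Minicozzi over to graphs, and Kleiner \cite{Kl} proved it for groups of polynomial growth. Hua, Jost and Liu \cite{HJL} considered semiplanar graphs, i.e.\ graphs that tessellate a surface, whose combinatorial curvature
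$$\Phi(x)=1-\frac{d_x}{2}+\sum_{\sigma\ni x}\frac1{\deg(\sigma)}$$
is nonnegative at every vertex. They obtained $\dim H^d\le Cd^2$ for $d\geq1$, which Hua and Jost \cite{HJ} improved to $Cd$. He and Hua \cite{HH} treated penny graphs with bounded facial degree. For graphs of bounded degree, finite dimensionality is now also known under nonnegative Bakry--\'Emery curvature, by Guo, Huang and Huang \cite{GHH} together with \cite{De}, and under nonnegative Lin--Lu--Yau curvature, by Bai, Cheng and Hua \cite{BCH}.

Our setting is a polygonal complex $G=(V,E,F)$: an infinite connected locally finite graph with a family $F$ of closed walks, called faces. It need not be planar. We say that $G$ has \emph{finite type} if it has finitely many ends and $H_1(G;\Z_2)$ is finite, see Definition \ref{DEF}. Every infinite semiplanar graph on a surface of finite topological type is an example. Give each edge the weight
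\begin{equation}\label{W}
w(e)=\sum_{\sigma\ni e}\deg(\sigma)^2,
\end{equation}
where a face is counted as often as it traverses $e$. Let $B_r$ be the closed ball of radius $r$ about $o$ in the graph distance $d^G$, and set
\begin{align*}
\capa(r)&=\min\Big\{\sum_{e=xy\in E}w(e)(f(x)-f(y))^2:\ f(o)=1,\ f=0\text{ outside }B_r\Big\},\\
\alpha(G)&=\liminf_{r\to\infty}\ \capa(r)\log r .
\end{align*}
We call $\alpha(G)$ the \emph{aperture} of $G$. The corresponding quantity for a flat cone of angle $\theta$ equals $\theta$, and on that cone $\dim H^d=1+2\lfloor\theta d/2\pi\rfloor$. The weights $w$ serve only to define $\alpha(G)$. Harmonicity always refers to the usual Laplace operator unless we say otherwise.

\begin{theorem}\label{MAIN}
Let $G$ be a polygonal complex of finite type with $k$ ends. Then for any $d>0$,
$$\dim H^d(G)\le k\big(1+4\alpha(G)d\big).$$
\end{theorem}

Firstly, we apply this to graphs of quadratic volume growth. We write $|B_r|=\sum_{x\in B_r}d_x$.

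\begin{theorem}\label{QUAD}
Let $G$ be a polygonal complex of finite type with $k$ ends and bounded $w$. Suppose that $A=\limsup_{r\to\infty}|B_r|/r^2<\infty$. Then for any $d>0$,
$$\dim H^d(G)\le k\big(1+4\|w\|_\infty A\,d\big).$$
In particular, if $G$ is semiplanar with facial degrees at most $D$, then $\dim H^d(G)\le k(1+8D^2Ad)$.
\end{theorem}

Only an upper volume bound at one point is assumed. Together with the volume estimates of \cite{HJL}, the theorem contains the linear bound of \cite{HJ}. For $k=1$ and $A=0$ it says that every harmonic function of polynomial growth is constant, which was proved in \cite{HJL} for nonnegatively curved graphs with a face of degree at least $43$. Examples \ref{EX1} and \ref{EX2} show that the order $Ad$ is optimal, that $r^2$ cannot be replaced by $r^2\psi(r)$ for any $\psi\to\infty$, and that the hypothesis on $H_1$ cannot be dropped.

Secondly, the method gives a Riemannian theorem in every dimension.

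\begin{theorem}\label{RIEM}
Let $M$ be a complete connected noncompact $n$-manifold with $\mathrm{Ric}\ge-(n-1)$ and $\vol B_1(x)\ge v>0$ for all $x\in M$. Suppose that $H_1(M;\Z_2)$ is finite, that $M$ has $k<\infty$ ends, and that $A=\limsup_{r\to\infty}\vol B_r(o)/r^2<\infty$. Then for any $d>0$,
$$\dim H^d(M)\le k\big(1+C(n,v)A\,d\big).$$
\end{theorem}

Thirdly, we turn to random planar maps. The basic examples are the uniform infinite planar triangulation (UIPT) of Angel and Schramm \cite{AS} and the uniform infinite planar quadrangulation (UIPQ) of Krikun \cite{Kr}. They have unbounded degrees and volume growth of order $r^4$. Gurel-Gurevich and Nachmias \cite{GN} proved that they are parabolic. Among the open problems at the end of \cite{BDKY}, Benjamini, Duminil-Copin, Kozma and Yadin asked whether the harmonic functions of prescribed polynomial growth on the UIPQ form a finite dimensional space. The answer is yes, and it extends to a family of models with unbounded faces.

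\begin{theorem}\label{RAND}
Let $G$ be the UIPQ, the loopless or the simple UIPT, or the infinite critical Fortuin--Kasteleyn map with parameter $q\in[0,\infty)$. Then $\EE\,\alpha(G)<\infty$. Hence, almost surely, for all $d>0$,
$$\dim H^d(G)\le1+4\alpha(G)d<\infty .$$
\end{theorem}

The case $q=1$ is the uniform infinite planar map, and $q=0$ is the spanning tree weighted map. To bound $\alpha(G)$ we need a logarithmic lower bound for a weighted effective resistance. For unit weights this order was predicted by Gwynne and Miller \cite{GM} for the UIPT and related models, and proved by them for mated-CRT maps. We derive what we need from the bounded degree estimate of \cite{GN} by a switching argument. Theorem \ref{RAND} is an upper bound only: we do not prove that these maps carry nonconstant harmonic functions of polynomial growth.

Finally, for statistically homogeneous tessellations, the pointwise curvature condition of \cite{HJL} can be replaced by its average, which is then also necessary.

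\begin{corollary}\label{UNI}
Let $(G,o)$ be an ergodic unimodular random tessellation of the plane with bounded vertex and facial degrees. If $\EE\,\Phi(o)\ge0$, then almost surely $\dim H^d(G)=O(d)$ as $d\to\infty$. If $\EE\,\Phi(o)<0$, then almost surely $\dim H^0(G)=\infty$.
\end{corollary}

Our proof has three ancestors: the length-area method \cite{Ah}, the use of Gram determinants to count harmonic functions \cite{CM1,Li,LW,Kl}, and Tim\'ar's argument for the connectedness of cuts \cite{Ti}. The closest is the work of Li and Wang \cite{LW}, who bound the growth of the determinant by eigenvalues of spheres. The new step is Lemma \ref{LEN}, which replaces all spectral information by connectedness.

The letters $C$ and $c$ denote positive constants whose values may differ between occurrences.

\section{Preliminaries}

Graphs may have loops and multiple edges. We fix an orientation of each edge and write $\nabla_ef=f(y)-f(x)$ for $e=xy$. A function $u$, with values in $\R$ or $\R^N$, is harmonic if $\sum_{e=xy}(u(y)-u(x))=0$ at every vertex $x$, the sum being over all edges at $x$. For $X\subset V$, let $E(X)$ be the set of edges with both endpoints in $X$, and $\partial X$ the set of edges from $X$ to $V\setminus X$. The number of ends is the supremum, over finite $X$, of the number of infinite components of $V\setminus X$.

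\begin{definition}\label{DEF}
A \emph{polygonal complex} $G=(V,E,F)$ is an infinite connected locally finite graph with a family $F$ of closed walks, such that every edge lies on at least one and at most finitely many of them. The degree $\deg(\sigma)$ of a face $\sigma\in F$ is its length. The group $H_1(G;\Z_2)$ is the space of finite mod $2$ cycles modulo the span of the faces. We say that $G$ has \emph{finite type} if this group and the number of ends are finite.
\end{definition}

If $G$ has finite type, then all large $r_0$ have the following property:
\begin{equation}\label{GEN}
\text{every cycle is a mod $2$ sum of faces and of cycles contained in $B_{r_0}$.}
\end{equation}
We use this only through the next lemma, whose proof is that of Tim\'ar \cite{Ti}.

\begin{lemma}\label{CUT}
Assume \eqref{GEN}. Let $X\supset B_{r_0}$ be a finite connected set of vertices and $Z$ a component of $V\setminus X$. Then the union of the faces that traverse an edge of $\partial Z$ is connected.
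\end{lemma}

\begin{proof}
Otherwise $\partial Z$ splits into nonempty sets $\Pi_1,\Pi_2$ such that no face traverses edges of both. A closed walk traverses $\partial Z$ an even number of times, so every face traverses $\Pi_1$ an even number of times. Cycles in $B_{r_0}$ avoid $\Pi_1$. By \eqref{GEN}, every cycle has an even number of edges in $\Pi_1$. But an edge of $\Pi_1$ and an edge of $\Pi_2$, joined by a path in $X$ and a path in $Z$, form a cycle with exactly one edge in $\Pi_1$.
\end{proof}

Next we collect some standard properties of the equilibrium potential.

\begin{lemma}\label{POT}
Let $G$ be a polygonal complex with $k$ ends and let $r\ge1$. There are a number $R\ge1/\capa(r)$ and a function $g:V\to[0,R]$, taking finitely many values, with the following properties.
\begin{enumerate}
\item[(i)] $\sum_ew(e)|\nabla_eg|^2=R$, $\ g\le d^G(o,\cdot)$, and $\osc_\sigma g\le\frac12$ for every face $\sigma$.
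\item[(ii)] For $t\in(0,R)\setminus g(V)$, the set $X_t=\{g<t\}$ is finite and connected, and its complement has at most $k$ components.
\item[(iii)] Every harmonic function $u$ satisfies
$$\sum_{e\in E(\{g\le R-1\})}|\nabla_eu|^2\le\max_{B_{r+1}}u^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of $B_r$ and the finite components of its complement. This is a finite set. Let $h$ minimize $\sum w(e)|\nabla_eh|^2$ subject to $h(o)=0$ and $h=1$ outside $\Omega$. Call the minimum $1/R$. Then $1/R\le\capa(r)$, and $g=Rh$ has energy $R$ and is $w$-harmonic on $\Omega\setminus\{o\}$.

By the maximum principle, every component of $X_t\subset\Omega$ contains $o$. Likewise, every component of $\{g>t\}$ contains a vertex outside $\Omega$, and hence an infinite component of $V\setminus B_r$. This proves (ii).

The flux of $g$ through $\partial X_t$ does not depend on $t$, and its integral over $(0,R)$ is the energy of $g$. Therefore
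\begin{equation}\label{FLUX}
\sum_{e\in\partial X_t}w(e)|\nabla_eg|=1 .
\end{equation}
In particular $|\nabla_eg|\le1/w(e)\le1$ on every edge. On a face $\sigma$ we get $\osc_\sigma g\le\frac12\deg(\sigma)\cdot\deg(\sigma)^{-2}$. This proves (i).

The function $\eta=\min\{1,R-g\}$ is supported in $\Omega$. By \eqref{FLUX},
$$\sum_e|\nabla_e\eta|^2\le\sum_ew(e)|\nabla_eg||\nabla_e\eta|=\int_{(R-1)_+}^R\sum_{e\in\partial X_t}w(e)|\nabla_eg|\,dt\le1 .$$
For harmonic $u$ we have $\sum_e\nabla_eu\,\nabla_e(\eta^2u)=0$, which can be rewritten as
$$\sum_e|\nabla_e(\eta u)|^2=\sum_{e=xy}u(x)u(y)|\nabla_e\eta|^2 .$$
Only vertices of $\Omega\cup B_{r+1}$ contribute on the right. There $|u|\le\max_{B_{r+1}}|u|$ by the maximum principle, and (iii) follows.
\end{proof}

The rest of this section is needed only in Section 5. A finite planar map is a connected graph embedded in the sphere, up to orientation preserving homeomorphism. It is rooted if an oriented edge is distinguished, and $o$ denotes the origin of that edge. A sequence of random rooted maps converges locally if the balls about $o$ of each fixed radius converge in law.

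The critical Fortuin--Kasteleyn (FK) map with $n$ edges is a rooted planar map $G$ with $n$ edges, chosen with probability proportional to $T_G(1+\sqrt q,1+\sqrt q)$. Here $T_G$ is the Tutte polynomial. This weight is the same for a map and for its dual.

\begin{theorem}[\cite{AS,Kr,Sh,Ch}]\label{LIM}
Uniform rooted loopless triangulations, uniform rooted simple triangulations, uniform rooted quadrangulations and critical FK maps converge locally as their size tends to infinity. Almost surely, the limits are locally finite, have finite faces and have one end.
\end{theorem}

These limits are the maps of Theorem \ref{RAND}. In a one-ended planar map every cycle has a finite side, and it is the sum of the faces on that side. So these maps are polygonal complexes of finite type with $k=1$.

We also use the following quantitative form of the recurrence theorem of Benjamini and Schramm \cite{BS2}. Here $R_{\rm eff}$ is the effective resistance for unit conductances, taken to be infinite if the target set is empty.

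\begin{theorem}[{\cite[Lemma 3.6 and Theorem 3.1]{GN}}]\label{GGN}
\ \begin{enumerate}
\item[(a)] Let $\rho$ be a uniform vertex of a finite simple planar graph with degrees at most $D$. There is $c=c(D)>0$ such that for all $j\ge2$, with probability at least $1-c^{-1}j^{-1/3}\log j$, there is a set $X$ of at most $j/c$ vertices with $R_{\rm eff}(\rho\leftrightarrow V\setminus X)\ge c\log j$.
\item[(b)] In a local limit of uniformly rooted finite planar graphs of bounded degree, almost surely there is $c>0$ for which such a set exists for every $j\geq 2$.
\end{enumerate}
\end{theorem}

\section{Length-Area Estimate and the Dimension Bound}

In this section, we prove Theorem \ref{MAIN}. We treat $N$ harmonic functions together, as one map to $\R^N$. Three lemmas are needed. The first says that a short connected set lies close to an affine subspace of small dimension.

\begin{lemma}\label{PROJ}
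Let $Y$ be a finite nonempty graph with at most $k$ components. Let $U$ map its vertices to $\R^N$, and put $L=\sum_{e}|\nabla_eU|$. Then there are $p\in\R^N$ and an orthogonal projection $P$ of $\R^N$ such that
$$\rank P\ge N+1-k-L,\qquad |P(U(x)-p)|\le1\quad\text{for all vertices $x$ of $Y$}.$$
\end{lemma}

\begin{proof}
Let $L_i$ be the contribution of the $i$-th component to $L$. That component has a closed walk traversing each of its edges twice. The image of the walk is a closed polygon of length $2L_i$, which is covered by at most $1+L_i$ closed unit balls. Altogether, the image of the vertex set is covered by unit balls with centers $p_1,\dots,p_m$, where $m\le k+L$. Take $p=p_1$, and let $P$ project onto the orthogonal complement of $p_2-p_1,\dots,p_m-p_1$.
\end{proof}

The second lemma is an isoperimetric inequality for harmonic maps. If the map has energy at least one in each of $N$ directions, then the image of the boundary has length at least of order $N$.

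\begin{lemma}\label{LEN}
Let $X\subset V$ be finite and nonempty, and let $Y\supset\partial X$ be a finite set of edges whose union has at most $k$ components. Let $U:V\to\R^N$ be harmonic, with $|\nabla_eU|\le1$ for $e\in Y$ and
\begin{equation}\label{ISO}
\sum_{e\in E(X)\cup Y}\nabla_eU(\nabla_eU)^T\ge I .
\end{equation}
Then
$$L:=\sum_{e\in Y}|\nabla_eU|\ge\frac{N+1-k}{2}.$$
\end{lemma}

\begin{proof}
Take $P$ and $p$ from Lemma \ref{PROJ}. The map $W=P(U-p)$ is harmonic, and $|W|\le1$ at the vertices of $Y$. By Green's formula,
$$\sum_{e\in E(X)\cup\partial X}|\nabla_eW|^2=\sum_{xy\in\partial X,\ y\notin X}\langle W(y),W(y)-W(x)\rangle\le\sum_{e\in\partial X}|\nabla_eU| .$$
For $e\in Y\setminus\partial X$ we have $|\nabla_eW|^2\le|\nabla_eU|^2\le|\nabla_eU|$. Multiply \eqref{ISO} by $P$ on both sides and take the trace. This gives
$$N+1-k-L\le\rank P\le\sum_{e\in E(X)\cup Y}|\nabla_eW|^2\le L .\qedhere$$
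\end{proof}

To achieve \eqref{ISO} at every level of the potential, we have to renormalize $U$ as the level rises. The total cost is controlled by the third lemma, which is familiar from the theory of least squares (see \cite{LaW}).

\begin{lemma}\label{DET}
Let $a_1,\dots,a_m\in\R^N$, $A_0=I$, $A_j=A_{j-1}+a_ja_j^T$ and $\omega_j=(a_j^TA_j^{-1}a_j)^{1/2}$. Then $\omega_j\le1$ and $\sum_j\omega_j^2\le\log\det A_m$.
\end{lemma}

\begin{proof}
We have $\det A_{j-1}=(1-\omega_j^2)\det A_j$, and $s\le-\log(1-s)$ for $0\le s<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
We may assume $\alpha=\alpha(G)<\infty$. Let $N$ be an integer with $k<N+1\le\dim H^d(G)$, and put $\mu=N+1-k\ge1$. We shall prove that
\begin{equation}\label{GOAL}
\mu^2\le4\alpha dN .
\end{equation}
Since $N=\mu+k-1\le k\mu$, this gives $N+1=k+\mu\le k+4k\alpha d$, as required.

Choose an $N$-dimensional space $K\subset H^d(G)$ of functions vanishing at $o$. Fix $r_0$ so large that \eqref{GEN} holds and no nonzero element of $K$ vanishes on $B_{r_0}$. Put $E_0=E(B_{r_0})$. The energy on $E_0$ is positive definite on $K$. Hence $K$ has a basis $u_1,\dots,u_N$ such that $U=(u_1,\dots,u_N)^T$ satisfies
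$$\sum_{e\in E_0}\nabla_eU(\nabla_eU)^T=I .$$
Let $r\to\infty$ along a sequence on which $\capa(r)\log r\to\alpha$, and take $g$ and $R$ from Lemma \ref{POT}. Then $R\to\infty$, and we assume $R>r_0+3$.

\emph{Step 1: area.} For an edge $e$, let $g^-(e)$ and $g^+(e)$ be the minimum and the maximum of $g$ on the union of the faces containing $e$. Put $h(e)=g^+(e)-g^-(e)$. The two extreme values are attained on one face or on two faces sharing $e$. Hence $h(e)\le1$ and $h(e)^2\le2\sum_{\sigma\ni e}(\osc_\sigma g)^2$. Since a face is a closed walk,
$$(\osc_\sigma g)^2\le\Big(\frac12\sum_{e\in\sigma}|\nabla_eg|\Big)^2\le\frac{\deg(\sigma)}4\sum_{e\in\sigma}|\nabla_eg|^2,$$
where edges are counted with multiplicity. By \eqref{W},
\begin{equation}\label{HEIGHT}
\sum_eh(e)^2\le2\sum_\sigma\deg(\sigma)(\osc_\sigma g)^2\le\frac12\sum_ew(e)|\nabla_eg|^2=\frac R2 .
\end{equation}

List the edges $e\notin E_0$ with $g^-(e)<R-2$ as $e_1,\dots,e_m$, in nondecreasing order of $g^-$. Apply Lemma \ref{DET} to $a_j=\nabla_{e_j}U$. These edges, and those of $E_0$, have both endpoints in $\{g\le R-1\}$. So Lemma \ref{POT}(iii) gives $\tr A_m\le Cr^{2d}$, with $C$ independent of $r$. Therefore
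\begin{equation}\label{AREA}
\sum_{j=1}^m\omega_j^2\le N\log(Cr^{2d}).
\end{equation}

\emph{Step 2: length.} Fix $t\in(r_0+1,R-2)\setminus g(V)$. Then $X_t\supset B_{r_0}$. Let $Y_t$ be the set of edges of the faces that traverse an edge of $\partial X_t$. By Lemmas \ref{CUT} and \ref{POT}(ii), the union of $Y_t$ has at most $k$ components. Moreover,
\begin{equation}\label{STRADDLE}
g^-(e)<t<g^+(e)\qquad\text{for }e\in Y_t .
\end{equation}
In particular $Y_t$ is disjoint from $E_0$, so it consists of edges of our list.

Let $j$ be the last index with $g^-(e_j)<t$, and put $\widetilde U=A_j^{-1/2}U$. Then
$$\sum_{e:\ g^-(e)<t}\nabla_e\widetilde U(\nabla_e\widetilde U)^T=I .$$
An edge with $g^-(e)<t$ lies on a face that has a vertex in $X_t$. That face is contained in $X_t$ or traverses $\partial X_t$, so $e\in E(X_t)\cup Y_t$. Thus $\widetilde U$ satisfies \eqref{ISO}. If $e_i\in Y_t$, then $i\le j$ and $A_i\le A_j$, whence
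$$|\nabla_{e_i}\widetilde U|^2=a_i^TA_j^{-1}a_i\le\omega_i^2\le1 .$$
Lemma \ref{LEN} now yields
\begin{equation}\label{LENGTH}
\sum_{i:\ e_i\in Y_t}\omega_i\ge\frac\mu2 .
\end{equation}

\emph{Step 3: conclusion.} Integrate \eqref{LENGTH} in $t$, and use \eqref{STRADDLE}, \eqref{HEIGHT} and \eqref{AREA}:
$$\frac\mu2(R-r_0-3)\le\sum_{i=1}^m\omega_ih(e_i)\le\Big(\frac{NR}2\log(Cr^{2d})\Big)^{1/2}.$$
Since $1/R\le\capa(r)$, it follows that
$$\mu^2\Big(1-\frac{r_0+3}R\Big)^2\le2N\capa(r)\log(Cr^{2d}).$$
Letting $r\to\infty$ along our sequence proves \eqref{GOAL}.
\end{proof}

\section{Graphs and Manifolds with Quadratic Volume Growth}

In this section, we deduce Theorem \ref{QUAD}, show that it is sharp, and then prove its Riemannian counterpart.

\begin{proof}[Proof of Theorem \ref{QUAD}]
Let $n_j$ be the number of edges between the spheres of radii $j-1$ and $j$ about $o$. Then $n_1+\dots+n_j\le\frac12|B_j|\le(\frac A2+o(1))j^2$. Summation by parts gives $\sum_{j\le r}n_j/j^2\le(A+o(1))\log r$. For integer $r$, the test function
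$$f(x)=\Big(1-\frac{\log(1+d^G(o,x))}{\log(1+r)}\Big)_+$$
shows that $\capa(r)\le\|w\|_\infty(\log r)^{-2}\sum_{j\le r}n_j/j^2$. Hence $\alpha(G)\le\|w\|_\infty A$, and Theorem \ref{MAIN} applies. In a semiplanar graph every edge lies on two faces, so $w\le2D^2$.
\end{proof}

\begin{example}\label{EX1}
Let $s_1<s_2<\cdots$ be a finite or infinite sequence of positive integers. For each $i$, take a copy $H_i$ of the half lattice $\{(x,y)\in\Z^2:x\ge0\}$. Glue its axis $\{y=0\}$ to the ray $\{(x,s_i):x\ge0\}$ of one fixed copy of $\Z^2$. With the unit squares as faces, we obtain a simply connected one-ended complex $G$ with $d_x\le6$, $w\le64$ and
$$|B_r|\le Cr^2\big(1+\sharp\{i:s_i\le r\}\big)\qquad(r\geq1).$$
Let $p$ be a discrete harmonic polynomial on $\Z^2$ with $p(x,-y)=-p(x,y)$ and $p(-1-x,y)=p(x,y)$. Then $p$ on $H_i$, extended by zero, is harmonic on $G$. For every odd $j$ there is such a $p$ of degree $j$. It is obtained by symmetrizing a discrete harmonic polynomial with leading term $\mathrm{Im}(x+\sqrt{-1}\,y)^j$.

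With $n$ half lattices we get $A\le Cn$ and $\dim H^d(G)\ge n\lfloor(d+1)/2\rfloor$. So the order $Ad$ is optimal. Given any $\psi(r)\to\infty$, a sufficiently sparse infinite sequence gives $|B_r|\le r^2\psi(r)$ for large $r$, while $\dim H^1(G)=\infty$.
\end{example}

\begin{example}\label{EX2}
Put $x_j=2^{2^j}$. Take the ray $P_0=\{0,1,2,\dots\}$ and, for each $i\ge1$, two copies $P_i^\pm$ of the ray $\{x_i,x_i+1,\dots\}$. For $j\ge i$, join the vertex $x_j$ of each of $P_i^\pm$ to the vertex $x_j+i$ of $P_0$. The resulting graph has one end and degrees at most $4$. A vertex with coordinate $x$ is at distance at least $cx$ from $0$, so $|B_r|=O(r\log\log r)$. Taking each edge, traversed back and forth, as a face, we have $w=8$ and $A=0$, but $H_1$ is infinite.

Define $u$ on $P_i^+$ by $u(x_i)=1$, with slope $m_j$ on $[x_j,x_{j+1}]$, where $m_i=1$ and $m_{j+1}=m_j+u(x_{j+1})$. Extend it by $-u$ on $P_i^-$ and by zero elsewhere. The result is harmonic. Since $u(x_j)\le m_j$, we have $m_{j+1}\le x_{j+1}m_j$. Hence $m_j\le x_1\cdots x_j\le x_j^2$ and $u(x)\le x^3$. As $i$ is arbitrary, $\dim H^3=\infty$.
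\end{example}

For the manifold case we use two standard consequences of the hypotheses of Theorem \ref{RIEM}. By volume comparison, all balls with radii between $\frac12$ and $7$ have volume between $c(n,v)$ and $C(n)$. By the Bochner formula and the local mean value inequality (see \cite{SC}), every harmonic function satisfies
\begin{equation}\label{MV}
\sup_{B_3(x)}|\nabla u|^2\le C(n,v)\int_{B_6(x)}|\nabla u|^2 .
\end{equation}
Summing over components, we see that \eqref{MV} holds with the same constant for harmonic maps to $\R^N$.

\begin{proof}[Proof of Theorem \ref{RIEM}]
Let $u_1,\dots,u_N\in H^d(M)$ be linearly independent and vanish at $o$, with $\mu=N+1-k\ge1$. As in Section 3, it suffices to prove $\mu^2\le CAdN$. In this proof $C$ and $c$ depend only on $n$ and $v$, and $B_r=B_r(o)$. The matrices
$$\Gamma_j=\Big(\int_{B_{20j}}\langle\nabla u_a,\nabla u_b\rangle\Big)_{a,b=1}^N$$
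are positive definite for large $j$. Fix such a $j$, so large that $B_{20j}$ also contains loops generating $H_1(M;\Z_2)$. Put $S=B_{20j+20}\setminus B_{20j}$, $V_j=\vol S$, and $U=\Gamma_{j+1}^{-1/2}(u_1,\dots,u_N)^T$. Then
\begin{equation}\label{TAU}
\tau_j:=\int_S|\nabla U|^2=\tr\big(I-\Gamma_{j+1}^{-1}\Gamma_j\big)\le\log\det\Gamma_{j+1}-\log\det\Gamma_j .
\end{equation}

Take the component of $o$ in a suitable regular sublevel set of a smooth approximation of the distance from $o$, and add the bounded components of its complement. This gives a compact connected smooth domain $X\supset B_{20j+10}$ with $\partial X\subset B_{20j+11}$. Its complement has at most $k$ components, and each component $Z$ has connected boundary. Indeed, otherwise a loop through $X$ and $Z$ would cross one component $\Sigma$ of $\partial Z$ exactly once. This is impossible, because the generators of $H_1(M;\Z_2)$ are disjoint from $\Sigma$, so that every loop has even intersection number with $\Sigma$. Thus $\partial X$ has at most $k$ components.

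Let $x_1,\dots,x_m$ be a maximal subset of $\partial X$ with mutual distances at least $1$ in $M$. Put $\omega_i=\sup_{B_3(x_i)}|\nabla U|$ and $L=\sum_i\omega_i$. The balls $B_6(x_i)$ lie in $S$ and have bounded overlap. Hence, by \eqref{MV},
$$m\le CV_j,\qquad\sum_i\omega_i^2\le C\tau_j,\qquad L\le C\sqrt{V_j\tau_j}.$$
Join two of the $x_i$ if their distance is at most $2$. Since the open unit balls about the $x_i$ cover $\partial X$, this graph has at most $k$ components. Choose a rooted spanning tree in each component and charge each tree edge to its endpoint farther from the root. This shows that the forest satisfies $\sum_e|\nabla_eU|\le2L$. Lemma \ref{PROJ} gives a harmonic map $W=P(U-p)$ with $\rank P\ge\mu-2L$ and $|W|\le1+3\omega_i$ on $B_3(x_i)$.

Let $\eta=(1-\mathrm{dist}(\cdot,X))_+$. Its gradient is supported in $\bigcup_iB_3(x_i)$, and integration by parts gives
$$\int_X|\nabla W|^2\le\int\eta|\nabla W|^2\le\int|W||\nabla W||\nabla\eta|\le C\sum_i(1+3\omega_i)\omega_i .$$
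By the normalization of $U$,
$$\mu-2L\le\rank P=\int_{B_{20j+20}}|\nabla W|^2\le\int_X|\nabla W|^2+\tau_j\le C(L+\tau_j).$$
So $\mu\le C(\sqrt{V_j\tau_j}+\tau_j)$, and therefore
\begin{equation}\label{TAU2}
\tau_j\ge\frac{c\mu^2}{V_j+\mu}.
\end{equation}

Let $A'>A$. For large $l$, the Cauchy--Schwarz inequality gives
$$\sum_{2^l\le j<2^{l+1}}\frac1{V_j+\mu}\ge\frac{4^l}{\vol B_{40\cdot2^l}+2^l\mu}\ge\frac c{A'} .$$
With \eqref{TAU} and \eqref{TAU2}, we get $\log\det\Gamma_j\ge(c\mu^2/A')\log j-O(1)$. On the other hand, the Caccioppoli inequality and quadratic volume growth give $\tr\Gamma_j=O(j^{2d})$, so that $\log\det\Gamma_j\le2dN\log j+O(1)$. Let $j\to\infty$ and then $A'\downarrow A$.
\end{proof}

\section{Analysis on Random Planar Maps}

In this section, we prove Theorem \ref{RAND} and Corollary \ref{UNI}. The medial graph of a planar map has degree four, so Theorem \ref{GGN} supplies a good test function on it. Transferring this function to the map costs powers of the degrees. We shall show that, on average, very little of its energy lies near vertices of large degree.

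We work with an auxiliary finite rooted map $Q$ from a class $\mathcal M$, carrying a weight $\pi(Q)$.

\emph{Case 1.} For the UIPT and the UIPQ, $\mathcal M$ is the class of loopless triangulations, simple triangulations or quadrangulations. Here $\pi=1$ and $G=Q$.

\emph{Case 2.} For FK maps, $\mathcal M$ is the class of quadrangulations, and $G$ corresponds to $Q$ under Tutte's bijection. The two color classes of $Q$ are the vertices and the faces of $G$, with the same degrees. The edges of $G$ are diagonals of the faces of $Q$, and the two maps have the same root vertex $o$. We put $\pi(Q)=T_G(1+\sqrt q,1+\sqrt q)$.

In both cases $Q$ has no loops and $\pi(Q)$ does not depend on the root. The total weight of the maps with $n$ vertices is at most exponential in $n$. Fix $\lambda\in(0,1)$ such that $\sum_Q\pi(Q)\lambda^{\sharp V(Q)}<\infty$. Let $\PP_n$ be the probability measure proportional to $\pi(Q)\lambda^{\sharp V(Q)}$ on the rooted maps in $\mathcal M$ with at least $n$ vertices. It is a mixture of the laws in Theorem \ref{LIM}, so under $\PP_n$ the map $G$ converges locally to the corresponding infinite map. Given the unrooted map $Q$, its root edge $e_0$ is uniform. The constants below depend only on the model and on $\lambda$.

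A corner of $Q$ is an angular sector between consecutive edges $e,e'$ at a vertex. The medial graph has the edges of $Q$ as its vertices and the corners as its edges. For an integer $r\ge2$ and $\varphi:E(Q)\to\R$, put
\begin{equation}\label{FORM}
\cE(\varphi)=\sum_{\text{corners }(e,e')}(\varphi(e)-\varphi(e'))^2+\frac1{r^2}\sum_e\varphi(e)^2 .
\end{equation}
Let $f$ be the Green function of this form, defined by $\cE(f,\varphi)=\varphi(e_0)$ for all $\varphi$. Put
\begin{equation}\label{VAR}
\gamma=f(e_0)=\cE(f)=\max_{\varphi\ne0}\frac{\varphi(e_0)^2}{\cE(\varphi)} .
\end{equation}
Degrees $d_v$ refer to $Q$. For a vertex $v$, let $J_v$ be the set of edges having an endpoint $x$ that is equal or adjacent to $v$ and satisfies $d_x\le d_v$. Let $\cB_v(\varphi)$ be the sum of those terms of \eqref{FORM} that involve an edge of $J_v$.

\begin{theorem}\label{MOM}
Uniformly in $n$ and $r$,
$$\EE_n\Big[\frac1\gamma\sum_vd_v^5\,\cB_v(f)\Big]\le C .$$
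\end{theorem}

The proof is a switching argument, as used in combinatorial enumeration. It rests on the following operation. Fix $m=10$. Let $v$ be a vertex of degree $\ell>m$, and let $S=\{e_1,\dots,e_m\}$ be a set of edges at $v$ other than the root edge. We list them in cyclic order, with indices modulo $m$, and write $e_i=vy_i$. The $y_i$ need not be distinct.

Replace each $e_i$ by two parallel edges $e_i^-,e_i^+$ bounding a digon. Split $v$ into vertices $v_1,\dots,v_m$, where $v_i$ receives $e_i^+$, $e_{i+1}^-$ and the edges between them. The digons merge into one face of degree $2m$. Put a new vertex $z$ in this face and join it to every $v_i$. This creates $m$ quadrangles $zv_{i-1}y_iv_i$. If $\mathcal M$ is a class of triangulations, add their diagonals $v_{i-1}v_i$. Call the result $Q'$, with the same root edge.

No loop is created, and a simple map stays simple, so $Q'\in\mathcal M$. We have $d_{v_i}\le\ell+m$, and the degree of every other old vertex increases by at most $m$.

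\begin{lemma}\label{INJ}
The map $(Q,v,S)\mapsto(Q',z)$ is injective, and $\PP_n(Q)\le\lambda^{-m}\PP_n(Q')$.
\end{lemma}

\begin{proof}
To recover $(Q,v,S)$, first delete, in the case of triangulations, the sides opposite to $z$ of the triangles at $z$. Then contract the edges at $z$, and collapse the $m$ resulting digons to edges.

The map $Q'$ has $m$ more vertices than $Q$, so it remains to check that $\pi(Q')\ge\pi(Q)$ in Case 2. Of the two dual maps encoded by $Q$, consider the one that has $v$ as a vertex. The operation replaces $v$ by a cycle $v_1\cdots v_m$. It is undone by contracting $m-1$ edges and deleting a loop. By the deletion-contraction rule, neither step increases $T(s,s)$ for $s\ge1$.
\end{proof}

Let $T$ be the set consisting of the edges $e_i^\pm$ and the new edges, and put $J'=(J_v\setminus S)\cup T$. Define $\cE'$, $f'$ and $\gamma'$ for $Q'$ as above. Let $\cB'$ be the sum of the terms of $\cE'$ that involve an edge of $J'$.

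\begin{lemma}\label{COMP}
We have $\ \cB_v(f)/\gamma\le C\ell\,\cB'(f')/\gamma'$.
\end{lemma}

\begin{proof}
Write $\cB=\cB_v$. The faces of $Q$, and hence its corners, persist in $Q'$. There are at most $6m$ new corners. Their sides belong to $T$, and they connect the at most $4m$ elements of $T$ in the medial graph. It follows that $\cE-\cB$ and $\cE'-\cB'$ are the same form in the values on $E(Q)\setminus J_v$.

Define $\bar f$ on $E(Q)$ by $\bar f(e_i)=f'(e_i^+)$ for $e_i\in S$, and $\bar f=f'$ elsewhere. Passing from $f'$ to $\bar f$ changes the differences across at most $4m$ old corners, each by at most $2\osc_Tf'$. Since $(\osc_Tf')^2\le4m\,\cB'(f')$, we get
\begin{equation}\label{RES}
\cB(\bar f)\le C\cB'(f').
\end{equation}
Hence $\cE(\bar f)\le C\gamma'$. The value of $\bar f$ on the root edge is $\gamma'$, so \eqref{VAR} gives $\gamma\ge\gamma'/C$.

Conversely, for $\varphi$ on $E(Q)$, define $\hat\varphi$ on $E(Q')$ to be $\varphi(e_i)$ on $e_i^\pm$, $\varphi(e_1)$ on the new edges, and $\varphi$ elsewhere. The differences across old corners are unchanged. The squared oscillation of $\varphi$ over the $\ell$ edges at $v$ is at most $\ell\,\cB(\varphi)$. Therefore
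\begin{equation}\label{EXT}
\cB'(\hat\varphi)\le C\ell\,\cB(\varphi).
\end{equation}

Now take $\varphi=f-\bar f$. Since $\varphi$ and $\hat\varphi$ agree on the root edge, $\cE(f,\varphi)=\cE'(f',\hat\varphi)$. The common terms of the two forms cancel, and \eqref{RES} and \eqref{EXT} give
\begin{align*}
\cB(\varphi)\le\cE(\varphi)&=\cE'(f',\hat\varphi)-\cE(\bar f,\varphi)\\
&=\cB'(f',\hat\varphi)-\cB(\bar f,\varphi)\le C\big(\ell\,\cB'(f')\,\cB(\varphi)\big)^{1/2}.
\end{align*}
Thus $\cB(\varphi)\le C\ell\,\cB'(f')$, and $\cB(f)\le2\cB(\varphi)+2\cB(\bar f)\le C\ell\,\cB'(f')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MOM}]
Each term of $\cE$ occurs in $\cB_v$ for a bounded number of vertices $v$ with $d_v\le m$. These vertices therefore contribute at most $C$.

Fix $\ell>m$ and a rooted map $Q'$, and consider all triples $(Q,v,S)$ with $d_v=\ell$ that produce $Q'$. By Lemma \ref{INJ}, they have distinct vertices $z$. Every edge of $J'$ has an endpoint from which $z$ is reached in one or two steps, each starting at a vertex of degree at most $\ell+m$. So a given term of $\cE'$ occurs in $\cB'$ for at most $8(\ell+m)^2$ of these triples. Hence the sum of $\cB'(f')/\gamma'$ over them is at most $C\ell^2$.

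For each $(Q,v)$ with $d_v=\ell$, there are at least $\binom{\ell-1}m$ choices of $S$. Summing over all triples and using Lemmas \ref{INJ} and \ref{COMP}, we obtain
$$\binom{\ell-1}{m}\,\EE_n\Big[\frac1\gamma\sum_{v:\ d_v=\ell}\cB_v(f)\Big]\le C\ell\sum_{(Q,v,S)}\PP_n(Q')\frac{\cB'(f')}{\gamma'}\le C\ell^3 .$$
Since $m=10$, the expectation on the left is at most $C\ell^{-7}$. Multiply by $\ell^5$ and sum over $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RAND}]
We first show that
\begin{equation}\label{GAMMA}
\PP_n(\gamma<c\log r)\le Cr^{-1/3}\log r .
\end{equation}
Subdivide every edge of the medial graph into three. The result is a simple planar graph with degrees at most $4$, and one fifth of its vertices are edges of $Q$. Apply Theorem \ref{GGN}(a) with $j=r$. Outside an event of probability at most $Cr^{-1/3}\log r$, we get a function with values in $[0,1]$ that equals $1$ at $e_0$, is supported on at most $Cr$ vertices, and has energy at most $C/\log r$. Its restriction $\varphi$ to $E(Q)$ satisfies $\cE(\varphi)\le C/\log r+C/r$. Now \eqref{GAMMA} follows from \eqref{VAR}.

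Next we build a test function on $G$. For each vertex $x$ of $G$, choose an edge $e(x)$ of $Q$ at $x$, with $e(o)=e_0$. Put
$$\psi(x)=\Big(1-\frac{d^G(o,x)}r\Big)_+\frac{f(e(x))}\gamma .$$
Then $\psi(o)=1$ and $\psi=0$ outside $B_r$. For any vertex $x$ of $Q$, let $\Delta_x$ be the largest degree among $x$ and its neighbors in $Q$, and let
$$b_x=\max_{e,e'\ni x}(f(e)-f(e'))^2+\frac1{r^2}\sum_{e\ni x}f(e)^2 .$$
Every edge $xy$ of $G$ satisfies
$$\gamma^2(\psi(x)-\psi(y))^2\le2\big(f(e(x))-f(e(y))\big)^2+\frac2{r^2}f(e(x))^2 .$$
In Case 1, the right side is at most $4(b_x+b_y)$, and $w\le32$. In Case 2, let $\sigma$ be either face of $G$ along the edge $xy$. As a vertex of $Q$ it is adjacent to $x$ and $y$. So the right side is at most $6(b_x+b_\sigma+b_y)$, and $\deg(\sigma)\le\min\{\Delta_x,\Delta_\sigma,\Delta_y\}$. When we sum over edges and their sides, a vertex $x$ of $Q$ occurs at most $2d_x$ times. In both cases we conclude that
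$$\capa(r)\le\frac C{\gamma^2}\sum_{x\in V(Q)}\Delta_x^3\,b_x .$$
Assign to $x$ a vertex $v$, equal or adjacent to $x$, with $d_v=\Delta_x$. All edges at $x$ lie in $J_v$, so $b_x\le d_v\cB_v(f)$ by the Cauchy--Schwarz inequality. At most $d_v+1$ vertices are assigned to $v$. Hence
$$\capa(r)\le\frac C\gamma\cdot\frac1\gamma\sum_vd_v^5\,\cB_v(f).$$
By Theorem \ref{MOM} and \eqref{GAMMA}, for every $\Lambda>0$,
\begin{equation}\label{FINAL}
\EE_n\min\{\Lambda,\capa(r)\log r\}\le C+C\Lambda r^{-1/3}\log r .
\end{equation}

The number $\capa(r)$ depends only on $B_{r+1}$ and on the degrees of the faces meeting it. The limit map has finite faces, so \eqref{FINAL} passes to the local limit. Fatou's lemma, as $r\to\infty$, gives $\EE\min\{\Lambda,\alpha(G)\}\le C$. Letting $\Lambda\to\infty$, we obtain $\EE\,\alpha(G)\le C$. The dimension bound is Theorem \ref{MAIN} with $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{UNI}]
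We use the dichotomy theorem of Angel, Hutchcroft, Nachmias and Ray \cite{AHNR}. It states that $\EE\,\Phi(o)\le0$, that $(G,o)$ is hyperfinite if equality holds, and that otherwise $G$ almost surely contains a transient subgraph.

In the first case, $(G,o)$ is a local limit of uniformly rooted finite subgraphs of itself, so Theorem \ref{GGN}(b) applies. The component of $o$ in a set of at most $j/c$ vertices lies in $B_{j/c}$. Hence $\capa(j/c)\le\|w\|_\infty/(c\log j)$ and $\alpha(G)<\infty$. The claim follows from Theorem \ref{MAIN}.

In the second case, $G$ is a transient tessellation of the plane with bounded degrees. By Benjamini and Schramm \cite{BS1}, the random walk converges to the boundary circle of the associated square tiling, and the law of the limit has no atoms. The probabilities of converging to disjoint arcs give infinitely many linearly independent bounded harmonic functions.
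\end{proof}

\end{document}
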